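\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathbf e}
\newcommand{\dd}{\mathbf d}
\newcommand{\bb}{\mathbf b}
\newcommand{\w}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cU}{\mathcal U}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title[Jumps of the Busemann process]{Jumps of the Busemann process and coalescence in all directions in the corner growth model without exact solvability}
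\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Busemann function, coalescence, competition interface, corner growth model, geodesic, jump process condition, last-passage percolation}
\subjclass[2020]{60K35, 60K37}

\begin{abstract}
In the corner growth model with exponential weights, the Busemann function across a lattice edge is a step function of the direction. This fact comes from an exact formula, and it underlies the description of the semi-infinite geodesics of that model in all directions at once. We prove the step function property for every bounded continuous weight distribution and for a large class of unbounded ones. The number of jumps in a compact set of directions has finite mean. This verifies the jump process condition of Janjigian, Rassoul-Agha and Sepp\"al\"ainen for these weights. Consequently, almost surely and in every direction simultaneously, the Busemann geodesics of each sign coalesce, and the exceptional directions are exactly those of the competition interfaces. No curvature of the limit shape is assumed.
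\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Geodesics of the corner growth model in all directions}
The corner growth model attaches independent, identically distributed weights to the sites of $\Z^2$ and studies the directed paths of largest total weight, called geodesics. For continuous weights and a direction fixed in advance, almost surely one semi-infinite geodesic leaves each site in that direction, and any two of them merge. These statements fail in a random set of directions. A description of all geodesics in a single environment must therefore treat uncountably many directions together. The tool for this is the Busemann process, the family of all Busemann functions indexed by direction.

Fan and Sepp\"al\"ainen \cite{FS} computed the law of this process for exponential weights. They found that across one edge it increases only by jumps, located at the points of a Poisson process. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS1} then showed that the geometry depends on a single qualitative feature of this answer: the points of increase do not accumulate. They named this the \emph{jump process condition}, proved that it is equivalent to the coalescence of Busemann geodesics in all directions, and derived from it the global structure of the geodesics. Its verification outside the exactly solvable cases was left as an open problem.

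\subsection*{The jump process condition for general weights}
This paper verifies the condition for all continuous weight distributions that satisfy the tail inequality \eqref{ass} below. Every bounded continuous distribution qualifies, the uniform one for instance. So do the gamma and Weibull distributions with shape parameter at least one, and finite mixtures of exponentials. We prove more than the condition requires, namely that the number of jumps is integrable.

Soft arguments do not seem to reach this. The Busemann process is monotone, so its large jumps are controlled by its mean, but the mean says nothing about the number of small jumps. We convert the count into a question of geometry. Two geodesics that leave a site in different directions travel together until they split at a \emph{root}. The sites that share a root form an \emph{island}, and the expected number of jumps is governed by the expected depth of an island. We show that the depth exceeds $t$ with probability at most $t^{-19/18+\ep}$, which is summable.

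The proof has three steps. First, removing one site from each row along a competition interface shows that Busemann increments fluctuate at most diffusively. Second, an adapted change of measure combined with this bound shows that the Busemann geodesics from one site occupy on average at most $t^{4/9+\ep}$ sites at distance $t$. Third, the same change of measure shows that, up to a small loss in the exponent of the probability, an island of depth $t$ has area at least $t^{3/2-\ep}$. Mass transport bounds the mean area of an island by the mean number of occupied sites, and $\frac49-\frac32=-\frac{19}{18}$.

\subsection*{Past work}
The related literature falls into three groups.

\smallskip
\emph{Solvable models.} Uniqueness and coalescence of geodesics for exponential weights were studied by Ferrari and Pimentel \cite{FP} and Coupier \cite{C}. The picture in all directions was completed in \cite{FS,JRS1}. Counterparts for Brownian last-passage percolation and the directed landscape are in \cite{SS,BSS}. All of these use explicit distributions.

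\smallskip
\emph{General weights.} Busemann functions and their geodesics were constructed by Georgiou, Rassoul-Agha and Sepp\"al\"ainen \cite{GRS1,GRS2}, with the strongest conclusions conditional on differentiability of the shape function. Differentiability was recently proved in \cite{JRS2} by adapting a first-passage argument from \cite{O1}, and we use it. Recent work also rules out bi-infinite geodesics in planar first-passage percolation \cite{O2} and extends Coupier's no-three-geodesics theorem to general weights \cite{N3G}. These last two results are not used here.

\smallskip
\emph{Methods.} The deletion in Section \ref{s:incr} is a last-passage form of the Ferrari--Pimentel representation of a second class particle by a hole-particle pair \cite{FP}. Raising the weights in a long thin region at bounded entropy cost goes back to \cite{NP,LNP} and was used to prove coalescence in \cite{DEP}. Perturbing weights by taking a maximum or minimum with independent copies appears in \cite{BC}. The link between jumps and the branching of geodesics at competition interfaces comes from the instability graph of \cite{JRS1}.

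\subsection*{Organization of the paper}
Section \ref{s:prel} gives the assumptions and the known facts that we use. Section \ref{s:res} states the results. Section \ref{s:incr} bounds Busemann increments, and Section \ref{s:boost} constructs the change of measure. Section \ref{s:pf} estimates the islands and proves the theorems.

\subsection*{Notation and conventions}
We write $\e_1=(1,0)$, $\e_2=(0,1)$ and $\dd=\e_1-\e_2$, and order $\Z^2$ coordinatewise. \emph{Level} $k$ is the antidiagonal $L_k=\{x\in\Z^2:x_1+x_2=k\}$. The site $x+j\dd$ is \emph{to the right} of $x$ if $j>0$. For real $s$, $s^+=s\vee0$ and $s^-=(-s)\vee0$. The constants $C,c\in(0,\infty)$ change from line to line. They may depend on the weight distribution and on the parameters $M,\ep,q$ introduced below, but on nothing else.

\section{Preliminaries}\label{s:prel}

\subsection{Busemann functions in the corner growth model}
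Let $\w=(\w_x)_{x\in\Z^2}$ be i.i.d. Throughout the paper we assume that $\w_0\ge0$ has a continuous distribution function and that for some $a\ge0$,
\begin{equation}\label{ass}
\P(\w_0>s+t+a)\le\P(\w_0>s)\,\P(\w_0>t)\qquad\text{for all }s,t\ge0.
\end{equation}
If $\w_0$ is bounded, the left side vanishes for large $a$. The inequality also holds if $\P(\w_0>s)$ lies between two positive multiples of $e^{-\lambda s}$, or if $-\log\P(\w_0>s)$ is convex for large $s$. It implies that $\w_0$ has an exponential moment.

For $u\le v$ let $G_{u,v}$ be the largest value of $\sum_{x\in\pi}\w_x$ over up-right lattice paths $\pi$ from $u$ to $v$, and put $G^\circ_{u,v}=G_{u,v}-\w_u$. The maximizing path is almost surely unique and is called the geodesic. An infinite path is a geodesic if all its finite segments are.

The shape function $g(\xi)=\lim_n n^{-1}G_{0,\lfloor n\xi\rfloor}$ is deterministic, concave and homogeneous \cite{M}. By \cite{JRS2} it is differentiable, hence $C^1$, in the open quadrant. We index directions by
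\[ \theta(\xi)=\partial_1g(\xi)-\partial_2g(\xi). \]
As $\xi$ runs through the open segment from $\e_1$ to $\e_2$, this function is continuous and nondecreasing. The asymptotics of $g$ at the axes \cite{M} show that its range is $\R$. Its level sets $\cU_\theta$ are disjoint compact subintervals of the segment, and they are single points if $g$ is strictly concave. On $\cU_\theta$ the gradient of $g$ takes a constant value $(\rho_\theta,\bar\rho_\theta)$, which is continuous in $\theta$ and satisfies $\rho_\theta-\bar\rho_\theta=\theta$.

As in \cite{FS}, infinite geodesics run southwest. A sequence $v_n$ is \emph{$\theta$-directed} if $|v_n|_1\to\infty$ and all limit points of $-v_n/|v_n|_1$ lie in $\cU_\theta$. Since $g$ is differentiable, the results of \cite{GRS1,GRS2} take the following form.

\begin{theorem}\label{t:known}
Fix $\theta\in\R$. Almost surely, for all $x,y\in\Z^2$ the limit
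\[ B^\theta_{x,y}=\lim_{n\to\infty}\,(G_{v_n,y}-G_{v_n,x}) \]
exists and is the same for all $\theta$-directed sequences. It is integrable, with $\E B^\theta_{0,\e_1}=\rho_\theta$ and $\E B^\theta_{0,\e_2}=\bar\rho_\theta$. Almost surely, every infinite southwest path $(x_k)$ with $B^\theta_{x_{k+1},x_k}=\w_{x_k}$ for all $k$ is a $\theta$-directed geodesic.
\end{theorem}

The limits make $B^\theta$ a shift-covariant function of $\w$. If $x$ and $y$ lie on levels at most $k$, then $B^\theta_{x,y}$ depends only on the weights on levels at most $k$. Furthermore $B^\theta_{x,y}+B^\theta_{y,z}=B^\theta_{x,z}$, and
\begin{equation}\label{rec}
B^\theta_{o,x}=\w_x+B^\theta_{o,x-\e_1}\vee B^\theta_{o,x-\e_2}\qquad\text{for all }o,x\in\Z^2.
\end{equation}
By the usual path-crossing inequality, $B^\theta_{x,x+\e_1}$ is nondecreasing in $\theta$ and $B^\theta_{x,x+\e_2}$ is nonincreasing. Hence $B^\theta_{x,x+j\dd}$ is nondecreasing in $\theta$ for $j>0$, and its mean is $j\theta$.

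We work on an event of full probability on which these properties hold for all rational $\theta$. For real $\theta$, let $B^{\theta\pm}$ be the limit of $B^\lambda$ as $\lambda$ tends to $\theta$ through rationals from above ($+$) or below ($-$). This family is the \emph{Busemann process}.

\subsection{Semi-infinite geodesics}
Put $A^\theta_x=B^\theta_{x-\e_1,\,x-\e_2}$. It is nondecreasing in $\theta$, and \eqref{rec} gives
\begin{equation}\label{IJ}
B^\theta_{x-\e_1,x}=\w_x+(A^\theta_x)^+,\qquad B^\theta_{x-\e_2,x}=\w_x+(A^\theta_x)^-.
\end{equation}
Also by \eqref{rec}, $A^\theta_x$ equals $\w_{x-\e_2}-\w_{x-\e_1}$ plus a function of the weights on lower levels. Thus almost surely $A^\theta_x\ne0$ for all $x$ and all rational $\theta$.

For rational $\theta$, the \emph{Busemann geodesic} $\bb^{\theta,y}$ starts at $y$ and leaves each site $x$ by the step $-\e_1$ if $A^\theta_x<0$ and by the step $-\e_2$ if $A^\theta_x>0$. By Theorem \ref{t:known} it is a $\theta$-directed geodesic. The following facts are immediate from \eqref{IJ}, monotonicity, and uniqueness of finite geodesics.
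\begin{itemize}
\item[(G1)] For $x\le y$ we have $B^\theta_{x,y}\ge G^\circ_{x,y}$, with equality if and only if $x\in\bb^{\theta,y}$.
\item[(G2)] If $\lambda\le\sigma$ and $y'$ is weakly to the right of $y$, then on every level $\bb^{\sigma,y'}$ is weakly to the right of $\bb^{\lambda,y}$.
\item[(G3)] Two geodesics from the same site do not meet again after they separate.
\end{itemize}
The step out of $x$ changes at most once as $\theta$ increases, at the value
\[ \theta^*(x)=\inf\{\theta\in\Q:A^\theta_x>0\}. \]
This is the parameter of the asymptotic direction of the competition interface rooted at $x$ \cite{GRS2}. Let $\cD=\{\theta^*(x):x\in\Z^2\}\cap\R$. For real $\theta$, the geodesic $\bb^{\theta\pm,y}$ is the limit of $\bb^{\lambda,y}$ as rational $\lambda$ tends to $\theta$ from above or below.

\section{Jumps of the Busemann process}\label{s:res}

This section states the results. They are proved in Section \ref{s:pf}. A \emph{step function} on $\R$ is a function that is constant on each component of the complement of some locally finite set.

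\subsection{The Busemann process between two sites}

\begin{theorem}\label{t:jump}
Assume \eqref{ass}. Almost surely, $\theta\mapsto B^{\theta+}_{x,y}$ is a step function for all $x,y\in\Z^2$. For a compact interval $I$, the number $N_I(x,y)$ of its jumps in $I$ has finite expectation. Moreover, for every $\ep>0$,
\[ \sup_{j\ge1}\;j^{-8/9-\ep}\;\E N_I(0,j\dd)<\infty. \]
\end{theorem}

In particular the jump process condition holds. On a horizontal edge, \eqref{IJ} shows that the process equals $\w_x$ until $\theta^*(x)$, and from then on it accumulates the marks of a point process of locally finite intensity. This is the form of the representation in \cite{FS}, where the point process is Poisson and the marks are exponential.

\subsection{Coalescence and exceptional directions}

\begin{theorem}\label{t:geod}
Assume \eqref{ass}. On one event of full probability, $\cD$ is countable and dense in $\R$, and the following hold for all $\theta\in\R$ and all $x,y\in\Z^2$.
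\begin{enumerate}
\item[(i)] The geodesics $\bb^{\theta+,x}$ and $\bb^{\theta+,y}$ coalesce, and so do $\bb^{\theta-,x}$ and $\bb^{\theta-,y}$. The coalescence points are step functions of $\theta$.
\item[(ii)] If $\theta\notin\cD$, then $B^{\theta-}=B^{\theta+}$, and $\bb^{\theta-,x}=\bb^{\theta+,x}$ is the only $\theta$-directed geodesic from $x$, if there is one. In particular, all $\theta$-directed geodesics coalesce.
\item[(iii)] If $\theta\in\cD$, then $B^{\theta-}\ne B^{\theta+}$, and $\bb^{\theta-,x}$ and $\bb^{\theta+,y}$ share only finitely many sites. The Busemann geodesics with parameter $\theta$ thus form exactly two coalescing families.
\end{enumerate}
\end{theorem}

That the jump process condition leads to such a description is due to \cite{JRS1}. We give the short deduction here, since our estimate bounds the changes of the coalescence point directly.

\begin{remark}
We do not identify the law of the jumps, and we do not expect the exponent $8/9$ to be sharp. Distributions that are unbounded below, or whose tails are heavier than exponential, are not covered. Assumption \eqref{ass} enters the proofs only through Theorem \ref{t:known} and Corollary \ref{c:reg}.
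\end{remark}

\section{Busemann increments along lattice lines}\label{s:incr}

Adding a constant to all weights changes neither the geodesics, nor the parameter $\theta$, nor the increments of $B^\theta$ within a level. After adding the constant $a$ of \eqref{ass}, we may assume in this section that
\begin{equation}\label{nbu}
\P(\w_0>s+t)\le\P(\w_0>s)\,\P(\w_0>t)\qquad\text{for all }s,t\ge0.
\end{equation}
Indeed, for the shifted weights this is \eqref{ass} when $s,t\ge a$, and otherwise one factor on the right equals $1$. In reliability theory \eqref{nbu} is the ``new better than used'' property.

\subsection{Deleting a site from each row}
Fix $n\ge1$. For $0\le w\le N$ define
\[ T_w(N)=G_{(w,1),(N,n)},\qquad F_w(N)=T_0(N)-T_w(N)\ge0. \]
By path crossing, $F_w(N)$ is nonincreasing in $N$.

\begin{lemma}\label{l:del}
For $w\ge0$, $N\ge w+1$ and $b>0$,
\[ \E\bigl(b-F_{w+1}(N)\bigr)^++\E\bigl[\,T_0(N)-T_0(N-1)\,;\,F_{w+1}(N)<b\,\bigr]\le\E\bigl(b-F_w(N-1)\bigr)^+. \]
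\end{lemma}

\begin{proof}
Put $\Phi(i,0)=0$ for $0\le i\le w$, $\Phi(i,0)=b$ for $i>w$, and $\Phi(-1,j)=-\infty$. For $i\ge0$ and $j\ge1$ define
\[ \Phi(i,j)=\w_{(i,j)}+\Phi(i-1,j)\vee\Phi(i,j-1). \]
Each row of $\Phi$ is nondecreasing, and $\Phi(N,n)=T_0(N)\vee(b+T_{w+1}(N))$. The competition interface between the two sources is given by $c_0=w$ and
\[ c_j=\inf\{i\ge c_{j-1}:\Phi(i,j)<\Phi(i+1,j-1)\}, \]
with $\inf\varnothing=\infty$.

Let $\Phi_0$ solve the same recursion with initial row identically $0$. We claim that $\Phi(i,j)=\Phi_0(i,j)$ whenever $i\le c_j$. This follows by induction. If $i\le c_{j-1}$, the claim applies to both parents of $(i,j)$. If $c_{j-1}<i\le c_j$, the maximum in the recursion is attained at $(i-1,j)$, to which the claim applies, and $\Phi\ge\Phi_0$ always. Since $\Phi_0(N,n)=T_0(N)$, it follows that $F_{w+1}(N)<b$ implies $N>c_n$.

Delete the site $(c_j,j)$ from each row and close the gap from the left:
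\[ \Psi(i,j)=\begin{cases}\Phi(i-1,j),&0\le i\le c_j,\\ \Phi(i,j),&i>c_j.\end{cases} \]
We always have $\Psi(N,n)\ge T_0(N-1)$, and $\Psi(N,n)=b+T_{w+1}(N)$ when $F_{w+1}(N)<b$. Therefore
\begin{equation}\label{low}
\Psi(N,n)\ge T_0(N-1)+\bigl[\,b-F_{w+1}(N)+T_0(N)-T_0(N-1)\,\bigr]\ind\{F_{w+1}(N)<b\}.
\end{equation}

For an upper bound, regard $\Psi$ as a last-passage process with the weights
\[ \zeta(i,j)=\Psi(i,j)-\Psi(i-1,j)\vee\Psi(i,j-1),\qquad i,j\ge1. \]
Let $\mathcal H_{i,j}$ be generated by the weights in the rows below $j$, by $\w_{(0,j)},\dots,\w_{(i-2,j)}$, and by $\w_{(i-1,j)}\ind\{c_j\le i-2\}$. These $\sigma$-algebras increase when the sites are read row by row, and the $\zeta$-variables that precede $\zeta(i,j)$ are $\mathcal H_{i,j}$-measurable. There are three cases, and $\mathcal H_{i,j}$ determines which one occurs.
\begin{enumerate}
\item If $i\le c_{j-1}$, then $\zeta(i,j)=\w_{(i-1,j)}$.
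\item If $c_j\le i-2$, then $\zeta(i,j)=\w_{(i,j)}$.
\item If $c_{j-1}<i$ and $c_j\ge i-1$, put
\[ s_0=\Phi(i-2,j)\vee\Phi(i-1,j-1),\qquad s_1=\Phi(i-2,j)\vee\Phi(i,j-1), \]
and $\delta=s_1-s_0\ge0$. Here $s_1$ is the larger of the $\Psi$-values at the two parents of $(i,j)$, and $\Phi(i-1,j)=s_0+\w_{(i-1,j)}$. If $\w_{(i-1,j)}\ge\delta$, then $c_j\ge i$ and $\zeta(i,j)=\w_{(i-1,j)}-\delta$. Otherwise $c_j=i-1$ and $\Phi(i,j)=s_1+\w_{(i,j)}$, so that $\zeta(i,j)=\w_{(i,j)}$.
\end{enumerate}
In the first two cases the conditional law of $\zeta(i,j)$ is that of $\w_0$. In the third case, for $s\ge0$, \eqref{nbu} gives
\[ \P(\zeta(i,j)>s\mid\mathcal H_{i,j})=\P(\w_0>\delta+s)+\P(\w_0<\delta)\,\P(\w_0>s)\le\P(\w_0>s). \]

Now $\Psi(N,n)$ is an increasing function of finitely many $\zeta$-variables. Replace them by independent copies of $\w_0$ one at a time, starting from the last. No replacement decreases the expectation. The initial row of $\Psi$ equals $0$ on $1\le i\le w$ and $b$ on $i>w$. After a shift by one column we obtain
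\[ \E\Psi(N,n)\le\E\bigl[T_0(N-1)\vee(b+T_w(N-1))\bigr]=\E T_0(N-1)+\E\bigl(b-F_w(N-1)\bigr)^+. \]
Together with \eqref{low} this proves the lemma.
\end{proof}

\subsection{Passage to the limit}

\begin{proposition}\label{p:cx}
Assume \eqref{nbu}, and let $\Gamma_w$ be a sum of $w$ independent exponential variables of mean one. For $\theta\in\R$, $w\ge1$ and convex $\varphi$,
\[ \E\varphi(B^\theta_{0,w\e_1})\le\E\varphi(\rho_\theta\Gamma_w)\qquad\text{and}\qquad\E\varphi(B^\theta_{0,w\e_2})\le\E\varphi(\bar\rho_\theta\Gamma_w). \]
\end{proposition}

\begin{proof}
By symmetry it is enough to treat $\e_1$. For $\alpha>0$ let $S^\alpha_w=B^{\theta((\alpha,1))}_{0,w\e_1}$ and $V^\alpha_w(b)=\E(b-S^\alpha_w)^+$. By Theorem \ref{t:known} and a rotation of the lattice, $F_w(\lfloor\alpha n\rfloor)$ converges in law to $S^\alpha_w$.

Choose $\alpha$ with $\theta((\alpha,1))=\theta$, let $\beta>\alpha$, and put $N_0=\lfloor\alpha n\rfloor$ and $N_1=\lfloor\beta n\rfloor$. Average Lemma \ref{l:del} over $N_0<N\le N_1$. Since $F_w$ is nonincreasing and $T_0$ is nondecreasing,
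\[ \E\bigl(b-F_{w+1}(N_0)\bigr)^++\E\Bigl[\frac{T_0(N_1)-T_0(N_0)}{N_1-N_0}\,;\,F_{w+1}(N_0)<b\Bigr]\le\E\bigl(b-F_w(N_1)\bigr)^+. \]
The ratio is nonnegative and converges in probability to $(g(\beta,1)-g(\alpha,1))/(\beta-\alpha)$. Let $n\to\infty$ and then $\beta\downarrow\alpha$. In the second limit $S^\beta_w\to S^\alpha_w$ in $L^1$, by monotonicity and continuity of the means. Dropping the superscript $\alpha$ and writing $\rho=\rho_\theta$, we get
\[ V_{w+1}(b)+\rho\,\P(S_{w+1}<b)\le V_w(b)\qquad\text{for all }b>0. \]
We have $V_{w+1}(b)=\int_0^b\P(S_{w+1}<s)\,ds$, so this is a differential inequality, and it integrates to
\[ V_{w+1}(b)\le\int_0^b\rho^{-1}e^{-s/\rho}\,V_w(b-s)\,ds. \]
Since $V_0(b)=b^+$, induction gives $V_w(b)\le\E(b-\rho\Gamma_w)^+$ for all $b$. The variables $S_w$ and $\rho\Gamma_w$ have the same mean, and the convex ordering follows.
\end{proof}

From now on fix an integer $M\ge1$ and let $\ep\in(0,1/100)$. For an integer $t\ge1$ let $\cG_t$ be the event that
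\begin{equation}\label{reg}
\bigl|B^\theta_{y,y+j\dd}-j\theta\bigr|\le t^\ep\sqrt j
\end{equation}
for all rational $\theta\in[-M,M]$, all $|y|_1\le4t$, and all $1\le j\le4t$.

\begin{corollary}\label{c:reg}
Under \eqref{ass}, $\P(\cG_t^c)\le C\exp(-ct^\ep)$.
\end{corollary}

\begin{proof}
The variable $B^\theta_{y,y+j\dd}$ is the difference of a horizontal and a vertical increment of length $j$. Apply Proposition \ref{p:cx} with $\varphi(s)=\exp(\pm cs/\sqrt j\,)$. This gives $\P(|B^\theta_{y,y+j\dd}-j\theta|\ge r\sqrt j\,)\le Ce^{-cr}$ uniformly in $\theta\in[-M,M]$. Take $r=t^\ep/2$ and a union bound over $y$, $j$, and $\theta\in t^{-1}\Z\cap[-M,M]$. Monotonicity extends the bound to the remaining $\theta$ with an additional error of at most $j/t\le4$.
\end{proof}

\section{Raising the weights of a cluster}\label{s:boost}

Let $\phi:L_0\to[-\infty,\infty)$ be a function of the weights on levels at most $0$, with $\phi(0)$ finite. For $y$ on a nonnegative level define the height
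\[ H(y)=\max\{\phi(z)+G^\circ_{z,y}:z\in L_0,\ z\le y\}. \]
The \emph{cluster} of the origin is
\[ \cC=\{y\ge0:H(y)=\phi(0)+G^\circ_{0,y}\}. \]
Whether $y$ belongs to $\cC$ is decided by the weights on the levels below $y$. If $y\in\cC$, then the whole geodesic from $0$ to $y$ lies in $\cC$. A tilde marks an object computed from a field $\wt\w$ in place of $\w$.

The next lemma says that, at bounded cost in probability, a cluster can be made either wide or much higher than its surroundings.

\begin{lemma}\label{l:boost}
There is a constant $c_*>0$ with the following property. Let $t\ge1$ be an integer, let $W\ge1$, and put $\eta=c_*\sqrt{t/W}$. On an enlarged probability space there is a field $\wt\w$ that agrees with $\w$ outside levels $1,\dots,t$ and satisfies the following.
\begin{enumerate}
\item[(a)] For each $q>1$ and each measurable set $\mathcal A$, $\P(\wt\w\in\mathcal A)\le C\,\P(\w\in\mathcal A)^{1-1/q}$.
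\item[(b)] $\cC\subset\wt\cC$, and $\wt H=H$ outside $\wt\cC$.
\item[(c)] With probability at least $1-Cte^{-c\eta}$, one of these alternatives holds:
\begin{enumerate}
\item[(c1)] $|\wt\cC\cap L_k|>W$ for at least $t/2$ values of $k\in\{1,\dots,t\}$;
\item[(c2)] $\wt H(y)\ge H(y)+\eta$ for all $y\in\cC$ on levels at least $t$.
\end{enumerate}
\end{enumerate}
The constants do not depend on $\phi$, $t$ or $W$.
\end{lemma}

\begin{proof}
Let $s=(tW)^{-1/2}$. Take an independent copy $\w'$ of $\w$ and independent Bernoulli variables $\chi_y$ with success probability $s$. We define $\wt\w$ one level at a time. For $1\le k\le t$, the set $\wt\cC\cap L_k$ is known once the lower levels are. Call level $k$ \emph{narrow} if this set has at most $W$ sites. A site is \emph{active} if it belongs to $\wt\cC$ and lies on a narrow level. Put $\wt\w_y=\w_y\vee\w'_y$ if $y$ is active and $\chi_y=1$, and put $\wt\w_y=\w_y$ otherwise.

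(a) Let $F$ be the distribution function of $\w_0$. Given the lower levels of $\wt\w$, the weights on level $k$ are independent, and an active one has density $1+s(2F-1)$ with respect to the law of $\w_0$. The variable $2F(\w_0)-1$ is uniform on $[-1,1]$, so the $q$th moment of this density is at most $e^{Cs^2}$. At most $W$ sites are active on each of $t$ levels. Hence the law of $\wt\w$ has a density with respect to the law of $\w$ whose $q$th moment is at most $e^{Cs^2tW}=e^C$. H\"older's inequality gives (a).

(b) Let $y\notin\wt\cC$. A path that attains $\wt H(y)$ avoids $\wt\cC$, for otherwise the origin would be an optimal starting point for $y$. Such a path uses only unchanged weights, so $\wt H(y)\le H(y)$. The reverse inequality holds because $\wt\w\ge\w$. If also $y\in\cC$, then $\phi(0)+\wt G^\circ_{0,y}\ge H(y)=\wt H(y)$, which contradicts $y\notin\wt\cC$.

(c) By continuity of $F$ we can choose $h$ so that $p=\P(\w_0>h)$ is positive and $4p^{1/4}\le e^{-1}$, and then $h_0>0$ so that $\P(\w_0>h+h_0)\ge p/2$. There are $2^t$ up-right paths from $0$ to $L_t$. By a union bound, outside an event of probability $4^tp^{t/4}\le e^{-t}$, each of them has at most $t/4$ weights above $h$ on levels $1,\dots,t$.

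Condition on $\w$. Fix $y\in\cC\cap L_t$ and let $0=y_0,\dots,y_t=y$ be its geodesic, which lies in $\cC\subset\wt\cC$. Call $k$ \emph{usable} if level $k$ is narrow and $\w_{y_k}\le h$. This is decided by the auxiliary variables on levels below $k$. Call a usable $k$ \emph{successful} if $\chi_{y_k}=1$ and $\w'_{y_k}>h+h_0$. Given the lower levels, this has probability at least $sp/2$, and it raises the weight of $y_k$ by at least $h_0$. By the binomial tail bound, the probability that at least $t/4$ levels are usable but fewer than $spt/16$ are successful is at most $e^{-cst}$.

If (c1) fails and the union bound above applies, then at least $t/4$ levels are usable. Note that $st=\sqrt{t/W}$, and take $c_*=h_0p/16$. A union bound over the at most $t+1$ choices of $y$ gives (c2) on level $t$. It extends to higher levels, because the geodesic from $0$ to a site of $\cC$ passes through $\cC\cap L_t$.
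\end{proof}

\section{Proofs of the results for Busemann functions and geodesics}\label{s:pf}

\subsection{Roots and islands}
A \emph{grid} $\Lambda$ is a finite set of rationals in $[-M,M]$ that contains $\pm M$. Its \emph{cells} are the closed intervals between consecutive points. A site $x$ \emph{splits} the cell $K=[\lambda,\sigma]$ if $A^\lambda_x<0<A^\sigma_x$. Each site splits at most one cell.

The geodesics $\bb^{\lambda,y}$ and $\bb^{\sigma,y}$ must separate, because $\cU_\lambda\cap\cU_\sigma=\varnothing$. Let the \emph{root} $r_K(y)$ be their last common site. It splits $K$. If $x$ splits $K$, define its \emph{island} to be
\[ \{y:r_K(y)=x\}=\{y:x\in\bb^{\lambda,y}\cap\bb^{\sigma,y}\}, \]
where the equality comes from (G3). If $x$ splits no cell, its island is empty. By (G2), an island meets each level in an interval, and refining the grid can only enlarge islands.

Let $J_k$ be the number of sites of $L_k$ in the island of the origin. Let $Z_t$ be the number of sites of $L_{-t}$ that lie on $\bb^{\theta,0}$ for some $\theta\in\Lambda$.

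\begin{lemma}\label{l:mt}
For all integers $j,t\ge1$,
\begin{align}
\sum_K\P\bigl(r_K(0)\ne r_K(j\dd)\bigr)&=\sum_{k\ge0}\E[J_k\wedge j],\label{mt1}\\
\sum_{0\le k<t}\E J_k&\le\E Z_t.\label{mt2}
\end{align}
\end{lemma}

\begin{proof}
The roots $r_K(0)$ and $r_K(j\dd)$ differ exactly when $0$ is among the $j$ rightmost sites of the interval in which the island of $r_K(0)$ meets $L_0$. Decompose according to the value $x$ of $r_K(0)$, translate by $-x$, and sum over $x$ and $K$. This gives \eqref{mt1}.

The same translation shows that the left side of \eqref{mt2} is the expected number of cells $K$ for which $r_K(0)$ lies above level $-t$. For each such cell, (G3) implies that the geodesics at its two endpoints cross $L_{-t}$ at different sites. By (G2) there are at most $Z_t-1$ such cells.
\end{proof}

\subsection{The number of branches of the geodesic tree}

\begin{proposition}\label{p:Z}
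Uniformly over grids, $\E Z_t\le Ct^{4/9+2\ep}$.
\end{proposition}

\begin{proof}
Put $W=t^{5/9}$ and $\eta=c_*\sqrt{t/W}=c_*t^{2/9}$. All sites $z,v,v'$ in this proof lie in the quadrant $\{x\le0\}$. For $z\in L_{-t}$ let $\cC(z)$ be the set of $v$ whose geodesic to $0$ passes through $z$. These sets are disjoint. Fix a site $o\in L_{-2t-1}$, and for $v\in L_{-2t}$ define
\[ \Xi^\theta(v)=G_{v,0}+(B^\theta_{o,v}-\w_v). \]
By \eqref{rec}, the term in parentheses depends only on the weights below level $-2t$. By (G1), $\bb^{\theta,0}$ crosses $L_{-2t}$ at the maximizer of $\Xi^\theta$.

Call $z$ \emph{wide} if $\cC(z)$ has more than $W$ sites on at least $t/2$ of the levels $-t-1,\dots,-2t$. Call $z$ \emph{robust} if there are $\theta\in\Lambda$ and $v\in\cC(z)\cap L_{-2t}$ such that
\begin{equation}\label{rob}
\Xi^\theta(v)\ge\Xi^\theta(v')+\eta\qquad\text{for all }v'\in L_{-2t}\setminus\cC(z).
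\end{equation}

\smallskip
\emph{Step 1. Few sites are wide or robust.} The levels $-t-1,\dots,-2t$ contain at most $t(2t+1)$ sites of the quadrant. So at most $6t/W=6t^{4/9}$ sites are wide.

Suppose that $m$ sites are robust, and choose for each a pair $(\theta,v)$ as in \eqref{rob}. Distinct robust sites have distinct parameters. Label the pairs so that $\theta_1<\dots<\theta_m$. Adding the inequalities \eqref{rob} for two consecutive pairs gives
\begin{equation}\label{mass}
B^{\theta_{i+1}}_{v_i,v_{i+1}}-B^{\theta_i}_{v_i,v_{i+1}}\ge2\eta.
\end{equation}
By monotonicity in $\theta$, this forces $v_{i+1}$ to lie to the right of $v_i$.

Partition $[-M,M]$ into $m_0\le Ct^{1/3}$ intervals with rational endpoints and length at most $t^{-1/3}$. Suppose that $\theta_i,\dots,\theta_{i'}$ are the parameters in one such interval, with endpoints $\lambda<\sigma$, and write $v_{i'}=v_i+R\dd$. Sum \eqref{mass} and use monotonicity and additivity. On $\cG_t$ we get
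\[ 2\eta\,(i'-i)\le B^\sigma_{v_i,v_{i'}}-B^\lambda_{v_i,v_{i'}}\le t^{-1/3}R+2t^\ep\sqrt R. \]
The lengths $R$ for the different intervals add up to at most $2t$. By the Cauchy--Schwarz inequality,
\[ 2\eta\,(m-m_0)\le2t^{2/3}+2t^\ep\sqrt{2tm_0}\le Ct^{2/3+\ep}. \]
Thus $m\le Ct^{4/9+\ep}$ on $\cG_t$. Since $m\le t+1$ always, Corollary \ref{c:reg} yields
\begin{equation}\label{few}
\sum_z\P(z\text{ is wide or robust})\le Ct^{4/9+\ep}.
\end{equation}

\smallskip
\emph{Step 2. A visited site can be made wide or robust.} Fix $z\in L_{-t}$. Apply Lemma \ref{l:boost} on the lattice rotated by $180^\circ$, with $z$ as the origin and with initial profile $z'\mapsto G_{z',0}$ on $L_{-t}$, extended by $-\infty$ outside the quadrant. The height is then $H(v)=G_{v,0}$, the cluster is $\cC(z)$, and only the levels $-t-1,\dots,-2t$ are modified. In particular the terms $B^\theta_{o,v}-\w_v$ do not change.

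Suppose that $z\in\bb^{\theta,0}$ for some $\theta\in\Lambda$. Then the maximizer $v$ of $\Xi^\theta$ lies in $\cC(z)$. Under (c1), $z$ is wide for $\wt\w$. Under (c2), $\wt\Xi^\theta(v)\ge\Xi^\theta(v)+\eta$, while by (b) $v\in\wt\cC(z)$ and $\wt\Xi^\theta=\Xi^\theta$ outside $\wt\cC(z)$. So $z$ is robust for $\wt\w$. By (a) and (c),
\[ \P(z\in\bb^{\theta,0}\text{ for some }\theta\in\Lambda)\le C\,\P(z\text{ is wide or robust})^{1-1/q}+Cte^{-c\eta}. \]
Sum over the $t+1$ sites $z$ and apply H\"older's inequality and \eqref{few}. This gives $\E Z_t\le Ct^{1/q}\,t^{4/9+\ep}$. Take $q=1/\ep$.
\end{proof}

\subsection{The depth of an island}

\begin{proposition}\label{p:depth}
Uniformly over grids and $k\ge1$, $\P(J_k>0)\le Ck^{-19/18+5\ep}$.
\end{proposition}

\begin{proof}
The event $\{J_k>0\}$ decreases in $k$, so it is enough to consider $k=2t$ with $t$ large. Refining the grid enlarges islands, so we may assume that all cells have length at most $1/t$. Put $W=t^{1/2-2\ep}$ and $\eta=c_*\sqrt{t/W}=c_*t^{1/4+\ep}$.

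Whether the origin splits a cell, and which one, is determined by the negative levels. If it splits $[\lambda,\sigma]$, put $\phi(z)=B^\lambda_{0,z}\vee B^\sigma_{0,z}$ for $z\in L_0$. Otherwise put $\phi=0$. In the first case \eqref{rec} gives
\[ H(y)=B^\lambda_{0,y}\vee B^\sigma_{0,y} \]
on all nonnegative levels. By (G1), $\cC$ is then the island of the origin, and $H(y)=B^\lambda_{0,y}=B^\sigma_{0,y}$ for $y\in\cC$. Let $\wt\w$ be the field given by Lemma \ref{l:boost}. Its law is absolutely continuous with respect to that of $\w$, and it agrees with $\w$ on levels at most $0$. So the same statements hold for $\wt\w$, with the same cell.

Suppose that $J_{2t}>0$, that both $\w$ and $\wt\w$ lie in $\cG_t$, and that (c1) or (c2) holds. We claim that
\begin{equation}\label{area}
\sum_{k=0}^{2t}\wt J_k\ge tW/2.
\end{equation}
Under (c1) this is clear. Assume (c2), fix $k\in\{t,\dots,2t\}$, and choose $y\in\cC\cap L_k$. Suppose that $y'=y+j\dd\notin\wt\cC$ for some $|j|\le W$. By (b), \eqref{reg} for $\w$, and $|j|(\sigma-\lambda)\le1$,
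\[ \wt H(y')=H(y')\le H(y)+B^\lambda_{y,y'}\vee B^\sigma_{y,y'}\le H(y)+j\lambda+1+t^\ep\sqrt W. \]
On the other hand $y\in\wt\cC$, so $\wt B^\lambda_{0,y}=\wt H(y)\ge H(y)+\eta$. Then \eqref{reg} for $\wt\w$ gives
\[ \wt H(y')\ge\wt B^\lambda_{0,y}+\wt B^\lambda_{y,y'}\ge H(y)+\eta+j\lambda-t^\ep\sqrt W. \]
Hence $c_*t^{1/4+\ep}\le1+2t^{1/4}$, which is false for large $t$. So $\wt J_k>W$ for all $t\le k\le2t$, and \eqref{area} holds.

By Markov's inequality, \eqref{mt2} and Proposition \ref{p:Z},
\[ \P\Bigl(\,\sum_{k=0}^{2t}J_k\ge tW/2\Bigr)\le\frac{2\,\E Z_{2t+1}}{tW}\le Ct^{-19/18+4\ep}. \]
Part (a) of Lemma \ref{l:boost} transfers this bound and Corollary \ref{c:reg} to $\wt\w$. With part (c),
\[ \P(J_{2t}>0)\le C\bigl(t^{-19/18+4\ep}\bigr)^{1-1/q}+C\exp(-ct^\ep)+Cte^{-c\eta}. \]
Take $q=2/\ep$.
\end{proof}

\subsection{Counting the jumps}

\begin{proof}[Proof of Theorem \ref{t:jump}]
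Fix $j\ge1$ and use the grids $\Lambda_m=2^{-m}\Z\cap[-M,M]$. Call a cell $K$ \emph{bad} if $r_K(0)\ne r_K(j\dd)$, and let $n_m$ be the number of bad cells of $\Lambda_m$. Split the sum in \eqref{mt1} at $k=j^2$. By \eqref{mt2} and Propositions \ref{p:Z} and \ref{p:depth},
\[ \E n_m\le\E Z_{j^2}+j\sum_{k\ge j^2}\P(J_k>0)\le Cj^{8/9+10\ep}. \]
The series converges because $5\ep<1/18$. Let $D$ be the set of points that lie in a bad cell of $\Lambda_m$ for every $m$. Then $|D|\le\liminf_m n_m$, and Fatou's lemma gives
\begin{equation}\label{D}
\E|D|\le Cj^{8/9+10\ep}.
\end{equation}

Let $K$ be a cell that is not bad, with common root $x$. By (G2), for every rational $\theta\in K$ the geodesics $\bb^{\theta,0}$ and $\bb^{\theta,j\dd}$ pass through $x$. Until then they follow the unique finite geodesics to $x$. So they coalesce, their segments up to the coalescence point do not depend on $\theta\in K$, and $B^\theta_{0,j\dd}=G_{x,j\dd}-G_{x,0}$.

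Every point of $(-M,M)\setminus D$ has a neighborhood covered by at most two such cells, and these share an endpoint if there are two. Hence the segments and the value $B^\theta_{0,j\dd}$ are constant over the rationals in each component of $(-M,M)\setminus D$. Taking one-sided limits, we reach the following conclusion for pairs of sites on the same level.
\begin{equation}\label{key}
\parbox{0.84\textwidth}{For every $\theta\in(-M,M)$ and each sign, $\bb^{\theta\pm,0}$ and $\bb^{\theta\pm,j\dd}$ coalesce. The coalescence point and $B^{\theta\pm}_{0,j\dd}$ are constant on each component of $(-M,M)\setminus D$.}
\end{equation}
Given $I$, choose $M$ with $I\subset(-M,M)$. Then $N_I(0,j\dd)\le|D|$. Since $\ep$ can be taken arbitrarily small, \eqref{D} gives the quantitative bound of the theorem.

By translation, the case $j=1$ applies to each $A_x$. By \eqref{IJ} it applies to each nearest-neighbor increment, and by additivity to each $B_{x,y}$. A countable union over $M$ and over pairs of sites completes the proof.
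\end{proof}

\begin{proof}[Proof of Theorem \ref{t:geod}]
We work on the event on which \eqref{key} holds, with $D$ finite, for all $M$, all $j$ and all translates. Each interval with rational endpoints is split by some site $x$, namely the root of the origin for that interval, and so it contains $\theta^*(x)$. Thus the countable set $\cD$ is dense.

(i) For $x$ and $y$ on the same level this is \eqref{key}. Suppose that $y$ is on a higher level than $x$. The part of $\bb^{\theta\pm,y}$ above the level of $x$ is decided by the steps out of finitely many sites, and each of these changes at most once as $\theta$ increases. So this case reduces to the previous one.

(ii) If $\theta\notin\cD$, the $\theta-$ and $\theta+$ steps agree at every site, so the two families of geodesics coincide. Let $z$ be the coalescence point of the geodesics from $x$ and $y$. By (G1), both $B^{\theta-}_{x,y}$ and $B^{\theta+}_{x,y}$ equal $G_{z,y}-G_{z,x}$.

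Let $\pi$ be a $\theta$-directed geodesic from $x$, and take rationals $\lambda<\theta<\sigma$. The sets $\cU_\lambda$, $\cU_\theta$, $\cU_\sigma$ are disjoint and ordered. So $\pi$ eventually lies strictly between $\bb^{\lambda,x}$ and $\bb^{\sigma,x}$, and by (G3) it lies weakly between them on every level. Letting $\lambda\uparrow\theta$ and $\sigma\downarrow\theta$ gives $\pi=\bb^{\theta-,x}=\bb^{\theta+,x}$.

(iii) Let $\theta=\theta^*(z)$. By Theorem \ref{t:jump}, $A^{\theta-}_z$ and $A^{\theta+}_z$ are attained at rationals on the two sides of $\theta$. Hence $A^{\theta-}_z<0<A^{\theta+}_z$, and $B^{\theta-}\ne B^{\theta+}$. The geodesics $\bb^{\theta-,z}$ and $\bb^{\theta+,z}$ take different first steps, so by (G3) they never meet again. By (i), $\bb^{\theta-,x}$ coalesces with the first of them and $\bb^{\theta+,y}$ with the second.
\end{proof}

\end{document}
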